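\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\rat}{RatCurves}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ini}{in}

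\begin{document}

\title[Homogeneous spaces of rational curves]{Fano manifolds whose rational curves through a general point form a homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J45; Secondary 14M15, 14M17}

\begin{abstract}
Occhetta, Sol\'a Conde and Wi\'sniewski proved that a Fano manifold of Picard number one is homogeneous if it carries an unsplit complete family of rational curves whose evaluation is smooth and has only rational homogeneous fibers. We drop the smoothness, and all conditions on special fibers, when the general fiber is a minimally polarized Hermitian symmetric space or a quadratic Veronese variety. Among the polarized homogeneous fibers that occur, these are exactly the ones for which this can be done. For an arbitrary homogeneous fiber, it suffices to check the original hypotheses away from codimension two in the universal family.
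\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem on Fano manifolds is to decide how much of such a manifold $X$ can be recovered from the rational curves through one of its points. Let $\cM\stackrel{p}{\longleftarrow}\cU\stackrel{q}{\longrightarrow}X$ be a \emph{complete} family of rational curves, that is, the universal family over an irreducible component of $\rat^n(X)$. It is \emph{unsplit} if $\cM$ is proper, and \emph{dominating} if $q$ is dominant. The curves through $x$ are parametrized by $\cM_x:=q^{-1}(x)$. Our starting point is the following result.

\begin{theorem}[{Occhetta, Sol\'a Conde, Wi\'sniewski \cite[Theorem 1.1, Corollary 4.5]{OSW}}]\label{thm:OSW}
Suppose that a Fano manifold $X$ of Picard number one carries an unsplit dominating complete family for which $q$ is smooth and every $\cM_x$ is rational homogeneous. Then $X$ and $\cU$ are rational homogeneous.
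\end{theorem}

In \cite{OSW} this is compared with the recognition theorem of Mok \cite{Mok} and Hong and Hwang \cite{HH}. The latter concerns only a general point $x$, and does not require $\cM$ to be proper. However, it assumes that the variety of minimal rational tangents (VMRT) at $x$, inside the projectivized tangent space, is projectively equivalent to that of a given homogeneous manifold associated to a long root. So both the model and the dimension of $X$ are prescribed. Theorem \ref{thm:OSW} prescribes neither, but imposes conditions at every point.

Recently Jiang and Li \cite[Theorem 35.2]{JL}, in their preprint on the Campana--Peternell conjecture, removed from Theorem \ref{thm:OSW} the homogeneity of the fibers. They keep the smoothness of $q$, which amounts to the freeness of all the curves of the family. This is the hypothesis that we remove here.

The fibers of $q$ are polarized by $L:=\omega_{\cU/\cM}$. For general $x$, the pair $(\cM_x,L)$ is the polarized family studied by Araujo and Castravet \cite{AC}. We call a polarization of a Hermitian symmetric space \emph{minimal} if it is the product of the ample generators of the Picard groups of the irreducible factors. Let $B\subset X$ be the set of points $x$ such that $q$ is not smooth along $\cM_x$, or $\cM_x$ is not rational homogeneous.

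\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold of Picard number one with an unsplit dominating complete family of rational curves. Assume that for a \emph{general} point $x\in X$ one of the following holds:
\begin{itemize}
\item[(a)] $(\cM_x,L)$ is a Hermitian symmetric space of compact type, possibly reducible, with its minimal polarization;
\item[(b)] $(\cM_x,L)\cong(\P^m,\cO(2))$;
\item[(c)] $\cM_x$ is rational homogeneous, and $q^{-1}(B)$ has codimension at least two in $\cU$.
\end{itemize}
Then $B$ is empty and $X$ is rational homogeneous.
\end{theorem}

Case (c) contains Theorem \ref{thm:OSW}. In cases (a) and (b) nothing is assumed about special fibers, about the dimension of $X$, or about the tangent map, which could be any linear projection. Nor is a homogeneous model assumed to exist. It follows, for instance, that $\Gr(4,8)$, $(\P^1)^4$ and $(\P^2)^3$, minimally polarized, are never the general fiber of such a family (Remark \ref{rem:list}).

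One would like the homogeneity of the general fiber to suffice by itself. This is false, and Theorem \ref{thm:main} is optimal in the following sense.

\begin{theorem}\label{thm:sharp}
\begin{itemize}
\item[(i)] Let $(F,L)$ be a polarized rational homogeneous manifold, not of type {\rm(a)} or {\rm(b)}. If it is the general fiber of an unsplit dominating complete family on some Fano manifold of Picard number one, then it is so on a nonhomogeneous one.
\item[(ii)] Case {\rm(a)} fails if one assumes only that the general $\cM_x$, rather than $\cM$, is proper.
\item[(iii)] Case {\rm(c)} fails if one assumes only that $B$ has codimension at least two in $X$.
\end{itemize}
\end{theorem}

We do not classify the nonhomogeneous manifolds arising in (i). For the local geometry of families whose VMRT is a flag variety, see \cite{Liu}.

As in \cite{Mok,HH}, the proof propagates information along the curves of the family. We transport the complete linear system $|L|$ of the fiber, rather than the VMRT. After the preliminaries of Section \ref{sec:prelim}, we show in Section \ref{sec:frames} that this system does not degenerate along a curve meeting $X\setminus B$. In Section \ref{sec:proof} we use it to build, near any point of such a curve, a bimeromorphic map from a trivial bundle to $\cU$. The smoothness of $X$ prevents this map from contracting curves, and this forces it to be an isomorphism. Theorem \ref{thm:sharp} is proved in Section \ref{sec:examples}.

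The last step of the proof is an application of Theorem \ref{thm:OSW}. The case $(\P^m,\cO(1))$ of Theorem \ref{thm:main} is known; see \cite{Ar}. The transport of lines in Lemma \ref{lem:transport} follows \cite[\S1.4]{JL}, where all curves are free. We include its proof, and use no result of that preprint.

\section{Families of rational curves and their fibers}\label{sec:prelim}

We work over $\C$, and refer to \cite[Chapter II]{Ko} for families of rational curves. Local arguments use the analytic topology. Projectivizations parametrize one-dimensional subspaces.

\begin{setup}\label{setup}
Let $X$ be a smooth projective variety, of any Picard number, with an unsplit dominating complete family whose general fiber $\cM_x$ is rational homogeneous of dimension $m$. The varieties $\cM$ and $\cU$ are normal, irreducible and projective. By a \emph{curve of the family} we mean a fiber $C$ of $p$. We say that $C$ meets, or lies in, a subset of $X$ if $q(C)$ does.

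Set $X^0:=X\setminus B$. The curves through a general point are free, and the tangent bundle of a rational homogeneous manifold is globally generated without higher cohomology. Hence $X^0$ is a dense Zariski open set, over which $q$ is a locally trivial bundle. We denote its polarized fiber by $(F,L)$, and write $F=G/P$ with $G=\Aut^0(F)$.
\end{setup}

\subsection{Free curves and vertical lines}

The next facts are standard; compare \cite[Lemma 1.8]{JL}.

\begin{lemma}\label{lem:basic}
Let $C$ be a curve of the family.
\begin{itemize}
\item[(i)] The line bundle $L$ is $q$-ample.
\item[(ii)] If $C$ is free, then $\cU$ and $q$ are smooth along $C$, and the relative tangent bundle satisfies $T_q|_C\cong\cO(-1)^{\oplus m}$.
\item[(iii)] If a local holomorphic section of $q$ passes through a point of $C$, then $C$ is free. In particular, every curve meeting $X^0$ is free.
\end{itemize}
\end{lemma}

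\begin{proof}
(i) Let $H$ be very ample on $X$, of degree $d$ on the curves. Then $dL+2q^*H=p^*\Xi$ for a line bundle $\Xi$ on $\cM$. On the ruled surface over a smooth curve $\Gamma\to\cM$ we have $L^2=0$, whence $(q^*H)^2=d\,\Xi\cdot\Gamma$. So $d\,\Xi$ is numerically the pullback of the ample Chow class by the finite map $\cM\to\Chow(X)$. The claim follows because $p$ is finite on the fibers of $q$.

(ii) For smoothness see \cite[II.3.5]{Ko}. Consider the sequence
$$0\to T_q|_C\to T_\cU|_C\to q^*T_X|_C\to0 .$$
The middle term is an extension of $T_{p(C)}\cM\otimes\cO_C$ by $T_C$, so its $H^1$ vanishes. Since the family is complete, $T_{p(C)}\cM=H^0(q^*T_X|_C)/H^0(T_C)$, so the last map is bijective on sections. Thus $T_q|_C$ has no cohomology, and this gives its splitting type.

(iii) Pulling back the family along the section gives a map $\Omega\times\P^1\to X$, with $\Omega\subset X$ open, which is the identity on $\Omega\times\{0\}$. Its derivatives along $\Omega$ are sections of $q^*T_X|_C$ generating one fiber. So this bundle has no negative summand.
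\end{proof}

By (ii), the bundle $\P(T_q|_C)$ is trivial on a free curve. Directions at different points of $C$ that correspond under the trivialization are called \emph{parallel}. A \emph{vertical line} is a morphism $\gamma:\P^1\to\cU$ such that $q\circ\gamma$ is constant and $\deg\gamma^*L=1$.

\begin{lemma}\label{lem:transport}
Let $C$ be a free curve of the family, let $u_0,u_1\in C$, and let $\gamma_1$ be a vertical line with $\gamma_1(0)=u_1$.
\begin{itemize}
\item[(i)] There is a vertical line $\gamma_0$ with $\gamma_0(0)=u_0$. If $\gamma_1$ is an immersion at $0$, then so is $\gamma_0$, and their tangent directions are parallel.
\item[(ii)] If $q(u_1)\in X^0$, then $\gamma_0$ extends to a holomorphic family of vertical lines $\gamma:O\times\P^1\to\cU$ with $\gamma(u,0)=u$, where $O$ is a neighborhood of $u_0$ in $\cU$.
\end{itemize}
\end{lemma}

\begin{proof}
Pull back $p$ along $p\circ\gamma_1$. The resulting ruled surface has a section of self-intersection $-\deg\gamma_1^*L=-1$, which is contracted in $X$. So the surface is $\mathbb F_1$, and its map to $X$ factors through a morphism $g:\P^2\to X$. The curve $C$ is identified with a line $\ell_0\subset\P^2$.

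As $C$ is free, the lines near $\ell_0$ give curves of the family. Since $\cM$ is proper, the cycle $g_*\ell$ lies in the image of $\cM$ in $\Chow(X)$ for every line $\ell$. In particular $g|_\ell$ is birational onto its image. The dual plane $\P^{2\vee}$ is smooth and its general point gives a free curve, so this family of maps lifts uniquely to the normalized space of rational curves. We obtain a morphism $\P^{2\vee}\to\cM$ under which $\cU$ pulls back to the flag manifold $\Fl\subset\P^2\times\P^{2\vee}$.

The pullback of $L$ to $\Fl$ is $\omega_{\Fl/\P^{2\vee}}$, which has degree one on the fibers of $\Fl\to\P^2$. Hence the pencil of lines through any point of $\ell_0$ is a vertical line through the corresponding point of $C$. At $u_1$ it is $\gamma_1$, and we let $\gamma_0$ be the pencil at $u_0$. The derivatives of the pencils along $C$ form a map
$$T_{\Fl/\P^2}|_C\cong\cO(-1)\longrightarrow T_q|_C\cong\cO(-1)^{\oplus m}.$$
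Such a map is given by a constant vector, which proves (i).

For (ii), choose a small ball $T\subset\cM$ around $p(C)$, and a section $\sigma:T\to q^{-1}(X^0)$ of $p$ through $u_1$. Since $q$ is locally trivial there and $F$ is homogeneous, $\gamma_1$ extends to a holomorphic family of vertical lines through the points $\sigma(t)$. After shrinking $T$, the corresponding family of ruled surfaces is $T\times\mathbb F_1$. The same construction gives a holomorphic map $T\times\Fl\to\cU$, with $p^{-1}(T)=T\times\ell_0$. For $u=(t,y)$ near $u_0$, let $\gamma(u,\cdot)$ be the pencil through $y$, parametrized so that $0$ corresponds to $\ell_0$.
\end{proof}

\subsection{Hermitian symmetric fibers}

Recall that $F$ is Hermitian symmetric if and only if the unipotent radical of $P$ is abelian.

\begin{lemma}\label{lem:herm}
If some curve of the family lies in $X^0$, then $F$ is Hermitian symmetric. In case {\rm(c)} such a curve exists, and $B$ has codimension at least two in $X$.
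\end{lemma}

\begin{proof}
Along such a curve $C$, consider the bundle $\mathfrak g$ of the Lie algebras $H^0(\cM_{q(u)},T_q)$, $u\in C$, and the subbundle $\mathfrak p$ of vector fields vanishing at $u$. The Killing form identifies the nilradical $\mathfrak n$ of $\mathfrak p$ with $(\mathfrak g/\mathfrak p)^\vee=T_q^\vee|_C\cong\cO(1)^{\oplus m}$. So the bracket $\bigwedge^2\mathfrak n\to\mathfrak n$ vanishes for reasons of degree.

In case (c) we have $\dim q^{-1}(B)<\dim\cM$, so a general curve avoids $B$. The last assertion holds because all fibers of $q$ have dimension at least $m$.
\end{proof}

Thus $F$ is Hermitian symmetric in all three cases of Theorem \ref{thm:main}.

\begin{notation}\label{not:cell}
Let $F$ be Hermitian symmetric, with base point $o$. The unipotent radical of a parabolic subgroup opposite to $P$ has an open orbit $\C^m\subset F$, with origin $o$, on which it acts by translations. The common Levi factor acts linearly, and contains the homotheties. The complement of $\C^m$ consists of prime divisors $H_i$, one for each irreducible factor of $F$. We have $L=\cO(\sum e_iH_i)$ with $e_i\geq1$, and $L$ is minimal when all $e_i=1$.

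We identify $H^0(F,L)$ with the space $V\subset\C[z_1,\dots,z_m]$ of polynomials having a pole of order at most $e_i$ along each $H_i$. It is graded, since the homotheties preserve the $H_i$. It contains the constants and the linear forms, since $L$ is very ample. We write $\dim V=r+1$, and let $N_0$ be the largest degree occurring in $V$.
\end{notation}

The second part of the next lemma is a form of the prolongation property of Landsberg and Manivel \cite{LM}.

\begin{lemma}\label{lem:V}
\begin{itemize}
\item[(i)] The orbit $\GL_m\cdot V$ is an affine variety.
\item[(ii)] If $L$ is minimal, there are finitely many lines in $F$ through $o$, with tangent vectors $v_1,\dots,v_h$, such that every polynomial annihilated by $\partial_{v_1}^2,\dots,\partial_{v_h}^2$ belongs to $V$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A linear map preserving $V$ extends to an automorphism of $F\subset\P(V^\vee)$ commuting with the homotheties. So the identity component of the stabilizer of $V$ is the Levi factor, which is reductive.

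(ii) The Schubert line of the $i$-th factor meets $\C^m$ in a root space, and is stable under the unipotent radical of $P$. Hence its translates through $o$ are linear subspaces of $\C^m$, and a general translate is an affine line parallel to one of them. By Kleiman's theorem, a polynomial with a pole of order $k$ along $H_i$ has degree $k$ on a general translate. So a polynomial annihilated by $\partial_v^2$, for all $v$ tangent to lines through $o$, has at most simple poles. Finitely many of these operators span all the others.
\end{proof}

\section{The linear system of the fibers along a curve}\label{sec:frames}

\begin{setup}\label{setup:local}
In Setup \ref{setup}, assume one of the conditions (a), (b), (c). Let $C$ be a curve of the family meeting $X^0$, let $u_0$ be any point of $C$, and set $b:=q(u_0)$. By Lemma \ref{lem:basic}, $q$ is smooth at $u_0$.

Choose a ball $\Omega$ around $b$ and a neighborhood $O\cong\Omega\times\Delta^m$ of $u_0=(b,0)$, with coordinates $(x,z)$, on which $q$ is the projection. Trivialize $L$ on $O$. We shrink these neighborhoods freely, and assume that every curve of the family through a point of $O$ meets $X^0$. Set $\Omega^0:=\Omega\cap X^0$.
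\end{setup}

Let $J^N:=\C[z]/(z)^{N+1}$. For a finite-dimensional space $K$ of jets or power series in $z$, let $\ini(K)$ be the span of the lowest homogeneous parts of its nonzero elements. It has the same dimension as $K$.

For $x\in\Omega^0$, we view $V_x:=H^0(\cM_x,L)$ as a space of power series at $(x,0)$. A change of trivialization does not affect $\ini(V_x)$, and a change of coordinates acts on it through its linear part. Since $F$ is homogeneous, $\ini(V_x)\in\GL_m\cdot V$. In particular $V_x$ injects into $J^N$ for $N\geq N_0$, and we obtain holomorphic maps
$$\theta_N:\Omega^0\to\Gr(r+1,J^N).$$

\begin{definition}
An \emph{adapted frame} consists of sections $s_0,\dots,s_r$ of $L$ on $q^{-1}(\Omega^0)\cup O$ such that:
\begin{itemize}
\item they restrict to a basis of $V_x$ for every $x\in\Omega^0$;
\item the germs $s_i(b,z)$ span a space $K$ with $\ini(K)\in\GL_m\cdot V$.
\end{itemize}
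\end{definition}

\begin{proposition}\label{prop:frame}
An adapted frame exists. In cases {\rm(b)} and {\rm(c)} it can be chosen holomorphic on all of $q^{-1}(\Omega)$.
\end{proposition}

The proof occupies the rest of the section. We begin with two observations.

\begin{remark}\label{rem:kernel}
Let $\mu_x$, $x\in\Omega$, be a holomorphic family of linear maps between finite-dimensional spaces. Suppose that $\dim\ker\mu_x\geq e$ on $\Omega^0$ and $\dim\ker\mu_b\leq e$. Then, by semicontinuity, the kernels form a subbundle of rank $e$ near $b$.
\end{remark}

\begin{lemma}\label{lem:jets}
Suppose that, for every $N\geq N_0$, the map $\theta_N$ extends holomorphically to a neighborhood of $b$, with $\ini(\theta_N(b))\in\GL_m\cdot V$. Then an adapted frame exists.
\end{lemma}

\begin{proof}
Let $K^N\subset J^N\otimes\cO$ be the subbundle defined by $\theta_N$ near $b$. Truncation gives a map $K^N\to K^{N_0}$. It is injective on the fiber at $b$, because $V$ has no element of degree greater than $N_0$. So it is an isomorphism near $b$.

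A frame of $K^{N_0}$ on $\Omega$ determines sections $s_0,\dots,s_r$ of $L$ on $q^{-1}(\Omega^0)$. It remains to see that they are holomorphic at $u_0$. The map of coherent sheaves $q_*L\to K^{N_0}$ is an isomorphism on $\Omega^0$. So there is a nonzero $f\in\cO_{X,b}$ such that each $fs_i$ is holomorphic at $u_0$. By the previous paragraph, every Taylor coefficient of $s_i$ with respect to $z$ belongs to $\cO_{X,b}$. Therefore
$$fs_i\in\bigcap_N\big((f)+(z)^N\big)\subset\cO_{\cU,u_0}.$$
By Krull's intersection theorem this ideal equals $(f)$, as required.
\end{proof}

\subsection{The minimal polarization}

\begin{proof}[Proof of Proposition \ref{prop:frame} in case {\rm(a)}]
Choose $u_1\in C$ lying over $X^0$, and identify $(\cM_{q(u_1)},u_1)$ with $(F,o)$. After a linear change of the coordinates $z$, parallel directions at $u_0$ and $u_1$ are given by the same vectors of $\C^m$.

Apply Lemma \ref{lem:transport} to the lines of Lemma \ref{lem:V}(ii). We get families $\gamma^j:O\times\P^1\to\cU$, $j=1,\dots,h$, whose members at $u_0$ are immersed at $0$ with direction $v_j$. Identify $(\gamma^j)^*L$ with the pullback of $\cO_{\P^1}(1)$, and trivialize the latter on the affine line with coordinate $\tau$. Its global sections become the polynomials of degree at most one in $\tau$. For a local section $s$ of $L$, set
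$$(D_js)(u):=\frac{\partial^2}{\partial\tau^2}\Big|_{\tau=0}\big((\gamma^j)^*s\big)(u,\tau).$$
This is a differential operator of order two in the variables $z$, with coefficients holomorphic on $O$. Its principal part at $u_0$ is a nonzero multiple of $\partial_{v_j}^2$. It annihilates $V_x$ for $x\in\Omega^0$, because an element of $V_x$ pulls back to a global section of $\cO_{\P^1}(1)$.

These operators induce a holomorphic family of linear maps
$$\mu_x:J^N\to(J^{N-2})^{\oplus h},\qquad x\in\Omega,$$
and $\theta_N(x)\subset\ker\mu_x$ for $x\in\Omega^0$. Let $s\in\ker\mu_b$ be nonzero, with lowest homogeneous part $Q$ of degree $k\leq N$. The part of degree $k-2$ of $D_js$ is a nonzero multiple of $\partial_{v_j}^2Q$. Hence $\partial_{v_j}^2Q=0$ for all $j$, and $Q\in V$.

Thus $\ini(\ker\mu_b)\subset V$. By Remark \ref{rem:kernel}, the kernels extend $\theta_N$ holomorphically to $b$, and $\ini(\theta_N(b))=V$. We conclude by Lemma \ref{lem:jets}.
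\end{proof}

\subsection{The Veronese polarization}

\begin{proof}[Proof of Proposition \ref{prop:frame} in case {\rm(b)}]
Here $F$ contains no curve of degree one. By Lemma \ref{lem:transport}(i), no vertical line passes through a point of $O$.

Let $x\in\Omega$ and $u\in\cM_x$. The point $u$ is a limit of points $u_\nu$ lying over $\Omega^0$. Each $u_\nu$ is joined to $(q(u_\nu),0)$ by a rational curve of $L$-degree two in its fiber. Since $L$ is $q$-ample, a subsequence of these curves converges to a cycle of degree two with rational components, which contains $u$ and $(x,0)$. A component through $(x,0)$ cannot have degree one, so the cycle is an irreducible curve. This has two consequences:
\begin{itemize}
\item $\cM_x$ is irreducible of dimension $m$, because it is smooth of this dimension at $(x,0)$;
\item a section of $L$ on $\cM_x$ with zero $2$-jet at $(x,0)$ vanishes at every point of $\cM_x$.
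\end{itemize}

The $2$-jet map $j^2:q_*L\to J^2\otimes\cO_\Omega$ is an isomorphism on $\Omega^0$. We claim that it is surjective at $b$. Given $e\in J^2$, write $fe=j^2s$ with $s\in(q_*L)_b$ and $0\neq f\in\cO_{X,b}$, where $f$ has as few prime factors as possible. Suppose that $g$ is a prime factor of $f$. By the second consequence, $s$ vanishes on the support of the divisor of $q^*g$. By the first, each component of this divisor is a union of fibers. So it meets $\Omega\times\{0\}$, where $q$ is smooth, and has multiplicity one. Since $\cU$ is normal, $s/g$ is holomorphic. This contradicts the choice of $f$ and proves the claim.

As $V$ consists of all polynomials of degree at most two, sections lifting a basis of $J^2$ form an adapted frame, holomorphic on $q^{-1}(\Omega)$.
\end{proof}

\subsection{Arbitrary polarizations}

\begin{proof}[Proof of Proposition \ref{prop:frame} in case {\rm(c)}]
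The homotheties act on $\Gr(r+1,J^N)$, and $\ini(K)$ is the limit of $K$ under this action. By \cite{BB}, the points whose limit lies in a given fixed component form a locally closed affine bundle over that component. The orbit $\GL_m\cdot V$ lies in one fixed component, and is affine by Lemma \ref{lem:V}(i). Hence
$$A_N:=\{K\mid\ini(K)\in\GL_m\cdot V\}$$
is an affine, locally closed subvariety of the Grassmannian.

By Lemma \ref{lem:herm}, $\Omega\setminus\Omega^0$ has codimension at least two. So $\theta_N:\Omega^0\to A_N$ extends to a holomorphic map $\Omega\to A_N$, and Lemma \ref{lem:jets} gives an adapted frame. It extends to $q^{-1}(\Omega)$, because $\cU$ is normal and $q^{-1}(B)$ has codimension at least two.
\end{proof}

\section{Homogeneity}\label{sec:proof}

We keep Setup \ref{setup:local}, and regard $F$ as embedded in $\P^r$ by $|L|$. We first turn the adapted frame into a trivialization of $q$.

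\begin{lemma}\label{lem:model}
After multiplying the adapted frame by an invertible matrix of holomorphic functions on $\Omega$, the map $\Phi:=(q,[s_0:\dots:s_r])$ takes values in $\Omega\times F$. It is an isomorphism over $\Omega^0$, and a local isomorphism at $u_0$.
\end{lemma}

\begin{proof}
After constant linear changes of $z$ and of the frame, the lowest homogeneous parts $P_i$ of the series $s_i(b,z)$ form a basis of $V$. Use this basis to embed $F$. Let $I_0\subset\Sym^2\C^{r+1}$ be the space of quadratic relations among the $P_i$; by Kostant's theorem it defines $F$. For $x\in\Omega^0$, the space $I(x)$ of quadratic relations among the $s_i|_{\cM_x}$ belongs to the orbit $\GL_{r+1}\cdot I_0$ in the Grassmannian.

Consider the holomorphic family of maps
$$\mu_x:\Sym^2\C^{r+1}\to J^{2N_0},\qquad Q\mapsto Q\big(s_0(x,z),\dots,s_r(x,z)\big).$$
We have $I(x)\subset\ker\mu_x$ on $\Omega^0$. Give the $i$-th variable the weight $\deg P_i$. If $Q\in\ker\mu_b$, then its part of lowest weight is a relation among the $P_i$. So $\dim\ker\mu_b\leq\dim I_0$. By Remark \ref{rem:kernel}, $I(x)$ extends holomorphically to $b$. Moreover, $I_0$ is the limit of $I(b)$ under the one-parameter subgroup defined by the weights.

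Each of $I(b)$ and $I_0$ thus lies in the closure of the orbit of the other, so the two orbits coincide. An orbit is open in its closure, hence $I(x)\in\GL_{r+1}\cdot I_0$ for all $x$ near $b$. Lifting locally to $\GL_{r+1}$, we may change the frame so that $I(x)=I_0$ for all $x$.

Now $\Phi$ maps into $\Omega\times F$. It is an isomorphism over $\Omega^0$, where the frame gives the complete linear system of each fiber. Since $V$ contains the constants and the linear forms, $\Phi$ is defined at $u_0$ and immerses the fiber there. So it is a local isomorphism at $u_0$.
\end{proof}

\begin{proposition}\label{prop:saturated}
In Setup \ref{setup}, assume {\rm(a)}, {\rm(b)} or {\rm(c)}. Then every curve of the family that meets $X^0$ lies in $X^0$.
\end{proposition}

\begin{proof}
In the notation of Setup \ref{setup:local}, we must show that $b\in X^0$. Write $\Phi(u_0)=(b,y_0)$. After shrinking $\Omega$, the inverse $\varphi$ of $\Phi$ is holomorphic on
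$$A:=(\Omega^0\times F)\cup(\Omega\times O'),$$
where $O'\subset F$ is a neighborhood of $y_0$. On $A$, the frame identifies $\varphi^*L$ with $\cO_F(1)$.

Choose $k>0$ and sections $t_0,\dots,t_l$ of $L^{k}$ defining a closed embedding $q^{-1}(\Omega)\subset\Omega\times\P^l$. In cases (b) and (c) we include $s_0^k,\dots,s_r^k$ among them, as Proposition \ref{prop:frame} allows. Each $\varphi^*t_j$ gives a holomorphic map $\Omega^0\to H^0(F,\cO_F(k))$. This map extends to $\Omega$, since it is determined linearly by the values of $\varphi^*t_j$ at finitely many points of $O'$.

Let $Z\subset\Omega\times F$ be the common zero set of the extended sections, and $Z_b\subset F$ its fiber over $b$. Then $Z\cap A=\emptyset$, and $\varphi$ extends to a holomorphic map over $\Omega$,
$$\varphi:W:=(\Omega\times F)\setminus Z\longrightarrow q^{-1}(\Omega).$$

\smallskip\noindent\emph{Step 1: $\varphi$ is a local isomorphism on $W$.}
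For $(x,y)\in W$, the map $x'\mapsto\varphi(x',y)$ is a local section of $q$. By Lemma \ref{lem:basic}, the curve through $\varphi(x,y)$ is free, and $\cU$ is smooth at this point. So the ramification locus of $\varphi$ is a divisor in $W$, disjoint from $A$. Any component of it would be of the form $(D\times F)\setminus Z$, for a divisorial component $D$ of $B\cap\Omega$. But such a set meets $\Omega\times O'\subset A$. Hence there is no ramification.

\smallskip\noindent\emph{Step 2: $Z_b$ is empty.}
In cases (b) and (c) this is clear, because the $\varphi^*s_i$ are the homogeneous coordinates of $\P^r$.

In case (a), suppose that a line $\ell\subset F$ meets $Z_b$ without lying in it. The restriction of $\varphi$ extends to a morphism $\gamma:\ell\to\cM_b\subset\P^l$. It is defined by forms of degree $k$ having a common zero, so $k\deg\gamma^*L<k$. As $L$ is ample on $\cM_b$, the map $\gamma$ is constant. This contradicts Step 1. So $Z_b$ contains every line that meets it. Since $F$ is connected by chains of lines and $y_0\notin Z_b$, we get $Z_b=\emptyset$.

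\smallskip
After shrinking $\Omega$, we have $Z=\emptyset$. Then $\varphi:\Omega\times F\to q^{-1}(\Omega)$ is a proper local isomorphism, which is bijective over the dense open subset $q^{-1}(\Omega^0)$. So it is an isomorphism, and $b\in X^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $X$ has Picard number one and the family is unsplit and dominating, any two points of $X$ are joined by a chain of its curves \cite[IV.4]{Ko}. Proposition \ref{prop:saturated} then gives $X^0=X$, and Theorem \ref{thm:OSW} applies.
\end{proof}

Proposition \ref{prop:saturated} does not use the Picard number, so we also obtain a relative statement.

\begin{corollary}
Let $X$ be a smooth projective variety with an unsplit dominating complete family satisfying {\rm(a)}, {\rm(b)} or {\rm(c)}. Then the general fiber of the rationally connected quotient of $X$ by this family is rational homogeneous of Picard number one.
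\end{corollary}

\begin{proof}
By \cite[IV.4.16]{Ko}, a general fiber $Y$ is a smooth projective variety, and is an equivalence class for chains of curves of the family. It meets $X^0$, so it lies in $X^0$. Then $q^{-1}(Y)$ is smooth, irreducible and a union of fibers of $p$. These curves are free, and their small deformations in $Y$ belong to $\cM$. So they form an unsplit complete family connecting $Y$. Hence $Y$ is a Fano manifold of Picard number one \cite[IV.3.13]{Ko}, and Theorem \ref{thm:OSW} applies.
\end{proof}

\begin{remark}\label{rem:list}
We describe the fibers that occur. Let $X$ be rational homogeneous of Picard number one, given by a node $i$ of the Dynkin diagram of $\Aut^0(X)$. By Borel's fixed point theorem, an unsplit complete family contains the Schubert line, so it is the family of lines. If its fiber $F$ is homogeneous, then so is $\cU$, and this forces $i$ to be a long root \cite[Theorem 4.3]{LM}.

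In this case, by \cite[Theorem 4.8]{LM}, the marked diagram of the Hermitian symmetric space $F$ is obtained by deleting $i$ and marking its neighbors $j$. The coefficient $e_j$ of $L$ is the multiplicity of the edge between $i$ and $j$. Hence $(F,L)$ determines $X$. The three varieties mentioned after Theorem \ref{thm:main} would give affine diagrams, so they do not occur.

The polarization is minimal unless $i$ lies on a multiple edge, that is, except in the following cases:
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c}
X&(F,L)&\dim X\\ \hline
{\rm C}_n/P_n,\ n\geq2&(\P^{n-1},\cO(2))&\binom{n+1}{2}\\
{\rm B}_{a+1}/P_a,\ a\geq2&(\P^1\times\P^{a-1},\cO(2,1))&3a+\binom a2\\
{\rm F}_4/P_2&(\P^2\times\P^1,\cO(2,1))&20\\
{\rm G}_2/P_2&(\P^1,\cO(3))&5
\end{array}$$
The first row is case (b).
\end{remark}

\section{Optimality}\label{sec:examples}

The manifolds below are well known. We only need to compute their families of rational curves.

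\begin{example}[Subspaces isotropic for several forms]\label{ex:forms}
Let $a,k\geq2$ and $E=\C^{(a+1)k}$. For general skew-symmetric forms $\omega_1,\dots,\omega_a$ on $E$, the common isotropic subspaces form a smooth subvariety of $\Gr(k,E)$. It contains points $S$ at which the forms induce an isomorphism $E/S\cong S^\vee\otimes\C^a$. Indeed, one can choose forms with this property at a given $S$. The defining equations are then transverse at $S$, so the property survives a perturbation of the forms.

Let $X$ be the component through such a point. Then $T_SX=\Sym^2S^\vee\otimes\C^a$, so $\dim X=a\binom{k+1}2$. A line of the Grassmannian through $S$ is given by a hyperplane $\ker\phi\subset S$ and a vector $v\in E/S$. It lies in $X$ if and only if $\omega_i(\ker\phi,v)=0$ for all $i$, that is, $v=\phi\otimes w$ with $w\in\C^a$. Its tangent direction is $\phi^2\otimes w$. Therefore the family of lines, which is unsplit, has general fiber
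$$(\P^{k-1}\times\P^{a-1},\cO(2,1)).$$
The tangent directions span $T_SX$, so $X$ is connected by chains of these lines. Hence $X$ is a Fano manifold of Picard number one.
\end{example}

\begin{example}[A Kronecker moduli space]\label{ex:kron}
Let ${\rm SL}_2$ act on $Y=\Gr(5,\C^2\otimes\C^7)$. For a one-dimensional subspace $\lambda\subset\C^2$, the Hilbert--Mumford weight of $S\in Y$ is $2\dim(S\cap(\lambda\otimes\C^7))-5$, which is never zero. So semistable points are stable. A point is unstable if and only if this intersection has dimension at least $3$ for some $\lambda$, and the unstable locus has codimension at least $3\cdot5-1=14$.

The stabilizer of a stable point is finite. An element $g\neq\pm1$ of it would split $S$ into two eigenspaces, one of dimension at least $3$. So $\PGL_2$ acts freely on the stable locus $Y^s$. The quotient $\pi:Y^s\to X$ is therefore a principal bundle over a smooth projective variety of dimension $42$. This variety is unirational, and $\Pic X$ injects into $\Pic Y^s=\Z$. Thus $X$ is Fano of Picard number one.

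On a line $\ell\subset Y^s$ we have an exact sequence
$$0\to\cO_\ell^{\oplus3}\to T_Y|_\ell\to\pi^*T_X|_\ell\to0 .$$
Hence the space of pointed lines in $Y^s$, modulo $\PGL_2$, is \'etale over the space of pointed stable maps to $X$. It also injects into it, because two lifts of one map differ by a morphism $\P^1\to\PGL_2$, which is constant.

The lines through a point of $Y$ form $\P^4\times\P^8$, and sweep out a cone of dimension $13$. By Kleiman's theorem this cone lies in $Y^s$ for a general point. So, for general $x\in X$, we obtain a connected component $\P^4\times\P^8$ of the space of stable maps pointed at $x$. It contains no reducible curve, hence no multiple cover, since the latter would degenerate to a reducible curve. We have thus found a dominating complete family on $X$ with proper general fiber $(\P^4\times\P^8,\cO(1,1))$.

If $X$ were homogeneous, this family would be unsplit. Remark \ref{rem:list} would then give $X\cong Y$, which has dimension $45$. So $X$ is not homogeneous.
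\end{example}

\begin{example}[The congruence of a three-form; see \cite{DFMR}]\label{ex:coble}
Let $\omega$ be a general alternating three-form on $\C^9$, and set
$$X=\{S\in\Gr(2,9)\mid\omega(S,S,\cdot)=0\}.$$
This is the zero locus of a general section of a globally generated bundle of rank $7$ and degree $6$. So $X$ is smooth of dimension $7$, and $-K_X=\cO(3)$.

Let $\mathcal P\subset X\times\P^8$ be the tautological $\P^1$-bundle. Its fiber over $[v]\in\P^8$ is the projectivized kernel of the form $\omega(v,\cdot,\cdot)$ on $\C^9/\C v$. These forms constitute a general section of a globally generated bundle on $\P^8$. So they degenerate along a Pfaffian cubic $Y$, and have corank $2$ on its smooth locus. They have corank $4$ on its singular locus $\Sigma$, and $\dim\Sigma\leq2$.

Thus $\mathcal P$ is a $\P^1$-bundle over $Y\setminus\Sigma$, and the preimage $\mathcal P_\Sigma$ of $\Sigma$ has dimension at most $5$. By Grothendieck's factoriality and Lefschetz theorems, $\Pic(Y\setminus\Sigma)=\Z$. Hence $\mathcal P$ is irreducible of Picard number two, and $X$ is a Fano manifold of Picard number one.

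A line of $X$ is a pencil of subspaces containing a common vector $v$. Let $B'\subset X$ be the image of $\mathcal P_\Sigma$; it has codimension at least two. For $S\notin B'$, each $[v]\in\P(S)$ determines exactly one line through $S$. So the evaluation of the family of lines is a $\P^1$-bundle over $X\setminus B'$. However, $X$ is not homogeneous: by Remark \ref{rem:list}, a homogeneous manifold with $F=\P^1$ has dimension $2$, $3$ or $5$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Parts (ii) and (iii) are Examples \ref{ex:kron} and \ref{ex:coble}.

For (i), we may assume that $(F,L)$ occurs on a homogeneous manifold. It then belongs to one of the last three rows of the table in Remark \ref{rem:list}. Example \ref{ex:forms} realizes the second row in dimension $3a$, taking $k=2$, and the third row in dimension $12$, taking $(k,a)=(3,2)$. The last row is realized in dimension $4$ by a general linear section of $\Gr(2,5)$ of codimension two: its lines through a general point form a linear section of $\P^1\times\P^2\subset\P^5$, which is a twisted cubic. In each case the dimension is smaller than that of the only homogeneous manifold with the given polarized fiber.
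\end{proof}

\end{document}
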